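\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Fill}{\operatorname{Fill}}

\begin{document}

\title[Computability of simplicial volume]{Simplicial volumes of negatively curved manifolds are computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simplicial volume of a closed manifold with hyperbolic fundamental group can be computed with any precision. In pinched negative curvature the computation is local, and so simplicial volume per unit volume is continuous under Benjamini--Schramm convergence.
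\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Simplicial volume}
We give only the definitions and facts that will be used; the book of Frigerio \cite{Fr} may be consulted for the rest. A real singular chain $\sum a_i\sigma_i$ has norm $\sum|a_i|$, and this norm descends to homology:

\begin{defn}
The {\it Gromov seminorm} $\|\alpha\|$ of a class $\alpha\in H_n(Y;\RR)$ is the infimum of the norms of the cycles representing it. The {\it simplicial volume} $\|M\|$ of a closed connected oriented manifold $M$ is the seminorm of its fundamental class.
\end{defn}

\noindent
Below, the letter $M$ always denotes such a manifold. The homology of a group $\Gamma$ carries the seminorm of a $K(\Gamma,1)$, which can also be read from the bar complex. The following facts are due to Gromov \cite{Gr} and Thurston \cite{Th}.

\begin{prop}
\label{facts}
Let $M$ have dimension $n\geq2$. Then:
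\begin{itemize}
\item $\|M\|$ equals the seminorm of the image of $[M]$ in $H_n(\pi_1M;\RR)$;
\item if $M$ is Riemannian, the ratio $\|M\|/\vol M$ depends only on the universal cover of $M$ (the proportionality principle);
\item in constant curvature $-1$ this ratio is $1/v_n$, where $v_n$ is the largest volume of an ideal simplex;
\item in curvature at most $-1$ it is bounded below by a positive constant depending on $n$.
\end{itemize}
\end{prop}

\noindent
Beyond constant curvature, exact values are rare. Bucher \cite{Bu} found the ratio for products of two hyperbolic planes. For the complex hyperbolic plane only estimates are available \cite{Pi}.

The coarse form of negative curvature is hyperbolicity \cite{BH}. In a geodesic space put
$$(x|y)_z=\tfrac12\big(d(x,z)+d(y,z)-d(x,y)\big).$$
Triangles are {\it $\delta$-thin} if $d(\gamma(t),\gamma'(t))\leq\delta$ whenever $\gamma,\gamma'$ are geodesics from a point $z$ to points $x,y$ and $0\leq t\leq(x|y)_z$. A finitely generated group is {\it hyperbolic} if its Cayley graph has this property for some $\delta$. Fundamental groups of closed negatively curved manifolds are examples.

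\subsection*{Computability of real numbers}
A real number is {\it computable} if some Turing machine, on input $k$, prints a rational within $2^{-k}$ of it. It is {\it right-computable} if a machine can list rational upper bounds converging to it. Such a list does not tell us when to stop. It does so once it is accompanied by a list of lower bounds with the same limit.

Binder, Braverman and Yampolsky \cite{BBY} used this scheme for filled Julia sets. They approximate the set from outside by preimages of a disk and from inside by repelling cycles, and observe that the two approximations meet when the set has no interior. We apply the same scheme to the Gromov seminorm. The hypothesis that closes the gap is now hyperbolicity.

\subsection*{Statements of Results}
Our main result is the following.

\begin{thm}
\label{mainthm}
There is a Turing machine which, given a finite presentation of a hyperbolic group $\Gamma$, a rational cycle in the bar complex representing a class $\alpha\in H_n(\Gamma;\RR)$ with $n\geq2$, and an integer $k$, outputs a rational within $2^{-k}$ of $\|\alpha\|$.

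In particular, one algorithm computes $\|M\|$ with any precision from a triangulation of $M$, for all manifolds $M$ with hyperbolic fundamental group.
\end{thm}

\noindent
Some hypothesis is needed, since no algorithm computes the simplicial volume of an arbitrary triangulated manifold \cite{We}. Heuer and L\"oh \cite{HL1} proved that every simplicial volume is right-computable, and asked whether all non-negative right-computable numbers occur in dimension four. What has been missing is a supply of lower bounds converging to the true value. Geodesic straightening gives lower bounds in negative curvature, and Mineyev's homological straightening \cite{Mi} gives them for hyperbolic groups, but both lose a multiplicative constant. Lower bounds by linear programming were found for one-relator groups in \cite{HL2}.

To our knowledge, computability was open already for complex hyperbolic surfaces. Theorem~\ref{mainthm} shows that for the complex and quaternionic hyperbolic spaces, and for the Cayley plane, the ratio $\|M\|/\chi(M)$ shared by all closed quotients is a computable number.

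\medskip
Our second result says that in pinched negative curvature the computation can be made locally. Fix $n\geq2$ and $a\geq1$. Let $\cX$ be the set of isometry classes of pointed, complete, simply connected Riemannian $n$-manifolds with sectional curvature in $[-a^2,-1]$. Its closure $\overline\cX$ in the pointed Gromov--Hausdorff topology is compact.

\begin{thm}
\label{secondthm}
For every $\ve>0$ there are $r>0$ and a continuous function $F:\overline\cX\to\RR$, with $F(X,x)$ depending only on the ball of radius $r$ about $x$, such that
$$\|M\|\ \leq\ \int_MF(\widetilde M,\tilde x)\,dx\ \leq\ \|M\|+\ve\vol M$$
for every $n$-manifold $M$ with sectional curvature in $[-a^2,-1]$. Here $\tilde x$ is a lift of $x$ to the universal cover $\widetilde M$.
\end{thm}

\noindent
Let $\mu_M$ be the distribution of $(\widetilde M,\tilde x)$ in $\overline\cX$ when $x$ is uniformly distributed in $M$. The theorem says that $\|M\|/\vol M$ is within $\ve$ of $\int F\,d\mu_M$. As in \cite{BBY}, the algorithm therefore has a continuity statement as a consequence:

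\begin{cor}
\label{continuity}
Let $M_j$ be $n$-manifolds with sectional curvature in $[-a^2,-1]$. If the measures $\mu_{M_j}$ converge weakly, then $\|M_j\|/\vol M_j$ converges, and its limit depends only on the limit measure.
\end{cor}

\noindent
This is a stable form of the proportionality principle. Its hypothesis follows from Benjamini--Schramm convergence of the $M_j$ in the smooth topology, because $\widetilde M$ is $T_xM$ with the metric pulled back by the exponential map. No bound on injectivity radii is required. For normalized Betti numbers, results of this type were obtained by Elek \cite{El} and by Abert, Bergeron, Biringer and Gelander \cite{ABBG}.

\section{Proof of the Main Theorem}

\subsection*{Idea of the proof}
The upper bounds come from cycles whose simplices have diameter at most $R$. For each $R$ the best such cycle is found by a finite linear program. The same programs give lower bounds, once we know that larger simplices save at most a factor $1+O(\log R/R)$.

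To see why this should be so, consider a tree. Mark its vertices independently with a small probability $\lambda$, and cut each edge of a simplex at the marks lying on it. The long legs of the simplex cancel, and what remains is either nothing or a single simplex of size about $1/\lambda$. Large simplices have been replaced by small ones at no cost in norm.

In a hyperbolic graph the geodesics along a leg need not coincide. Nevertheless, their marks can be made to agree along the whole leg with probability $1-O(\lambda)$. This is a random analogue of the canonical representatives of Rips and Sela \cite{RS}. Averaging over the marks gives a chain map of norm close to $1$.

\subsection*{Chains on weighted graphs}
Let $\delta\geq1$ and $D\geq2$ be integers. A {\it $(\delta,D)$-graph} is a connected locally finite graph with $\delta$-thin triangles, whose vertices $v\in V$ carry weights $m(v)>0$ such that closed balls in $V$ satisfy
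$$m(B(v,1))\geq1,\qquad m(B(v,r))\leq D^r\quad(r\geq1).$$
We assume that a group $\Gamma$ acts by weight-preserving automorphisms, freely on $V$. A Cayley graph of a hyperbolic group with $m\equiv1$ is an example. Other weights are needed only for Theorem~\ref{secondthm}.

Fix $n\geq2$. The letter $C$ denotes positive constants which may change from line to line. Each arises from $\delta,D,n$ by elementary operations, and so can be computed from them.

Let $C_k(V)$ be the real vector space spanned by the oriented simplices $[x_0,\dots,x_k]$ with $x_i\in V$, equipped with the $\ell^1$-norm. A simplex with a repeated vertex is zero, and $v*c$ denotes the cone from $v$ over a chain $c$. Simplices have finite stabilizers, so $C_*(V)$ is a projective resolution of $\RR$ over $\RR\Gamma$. The coinvariants $C_*(V)_\Gamma$, with the quotient norm, compute $H_*(\Gamma;\RR)$ together with the Gromov seminorm. Indeed, antisymmetrization and equivariant maps $V\to\Gamma\to V$ compare this resolution with the homogeneous bar resolution, in both directions, without increasing norms.

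The {\it Rips complex} $P_R$ consists of the simplices of diameter at most $R$.

\begin{lem}
\label{rips}
For $R\geq2\delta$ the complex $P_R$ is acyclic. There is an equivariant chain map $\psi:C_*(V)\to C_*(P_R)$ which is the identity on $C_*(P_R)$ and satisfies $\|\psi s\|\leq C(\diam s)^k$ for every $k$-simplex $s$ with $1\leq k\leq n$.
\end{lem}

\begin{proof}
We follow the contraction of Rips \cite{BH} and keep track of its cost. Let $c$ be a reduced $k$-cycle in $P_R$ with vertices in $B(v,\ell)$. We claim that $c$ bounds a chain in $P_R$ with vertices in $B(v,\ell)$ and of norm at most $(k+1)\ell\|c\|$.

Let $u\neq v$ be a vertex of $c$ farthest from $v$. Let $u'$ be the point at distance $\delta$ from $u$ on a geodesic to $v$, or $u'=v$ if $d(u,v)\leq\delta$. If $w$ is a vertex of $c$ with $d(u,w)\leq R$, then $d(u',w)\leq R$. This is clear when $u'=v$. Otherwise thinness gives $d(u',w)\leq2\delta$ if $d(v,u')\leq(u|w)_v$, and $d(u',w)\leq\delta+(d(u,w)-\delta)$ in the remaining case.

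Write $c=u*c_1+c_2$, where $c_1,c_2$ do not involve $u$. Then $\partial c_1=0$, and
$$c+\partial(u*u'*c_1)=u'*c_1+c_2.$$
So we can replace $u$ by $u'$ at a cost of at most $\|c_1\|$. The quantity $\sum_s|c_s|\sum_{w\in s}d(v,w)$, where the $c_s$ are the coefficients of $c$, drops by at least $\|c_1\|$. Initially it is at most $(k+1)\ell\|c\|$. After finitely many steps the cycle is supported on $\{v\}$, hence is zero. This proves the claim.

Define $\psi$ by induction on dimension. For one $k$-simplex $s\notin P_R$ in each orbit, fill $\psi\partial s$ by the claim, with $v$ a vertex of $s$ and $\ell=k\diam s$. Average the filling, with signs, over the stabilizer of $s$. The result lies within $k\diam s$ of $s$, as the induction requires, and has the stated norm.
\end{proof}

\noindent
Thus $C_*(P_R)_\Gamma$ also computes $H_*(\Gamma;\RR)$. Let $\|\alpha\|_R$ be the infimum of the norms of the cycles in this complex which represent $\alpha$. The main estimate is the following.

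\begin{prop}
\label{key}
There are integers $R_0\geq2\delta$ and $C_0$, computable from $\delta,D,n$, with the following property. For each integer $R\geq R_0$ there is an equivariant chain map $\Theta:C_*(V)\to C_*(P_R)$, equal to the identity in degree $0$, whose norm in degree $n$ is at most $1+\ve_R$, where
$$\ve_R=C_0\lceil\log_2R\rceil/R.$$
Consequently, for all $\alpha\in H_n(\Gamma;\RR)$,
\begin{equation}
\label{sandwich}
\|\alpha\|\leq\|\alpha\|_R\leq(1+\ve_R)\|\alpha\|.
\end{equation}
\end{prop}

\noindent
The last assertion follows from the first, since $\Theta$ is a map of projective resolutions and so induces the identity of $H_*(\Gamma;\RR)$.

\subsection*{Random marks}
Put $L=14\delta$. We first need a stable way to say that $z$ lies between $x$ and $y$. The averaging in the next proof is a variant of that of Mineyev \cite{Mi}.

\begin{lem}
\label{between}
Let $\kappa=(1-D^{-3\delta})^{1/L}$. There is a $\Gamma$-invariant function $p(z;x,y)\in[0,1]$ on $V^3$, symmetric in $x$ and $y$, such that:
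\begin{itemize}
\item $p(z;x,y)=1$ if $(x|y)_z\leq1$, and $p(z;x,y)=0$ if $(x|y)_z\geq L$;
\item $|p(z;x,y)-p(z;x,y')|\leq C\kappa^{(y|y')_z}$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $z$. If $d(z,u)\geq kL$, let $Q_k(u)$ be the $(\delta+1)$-neighborhood in $V$ of the set of points which are at distance $kL$ from $z$ on some geodesic from $z$ to $u$. If $\gamma$ is a geodesic from $z$ to a vertex $w$ with $(u|w)_z\geq kL$, then thinness gives
\begin{equation}
\label{balls}
B(\gamma(kL),1)\subset Q_k(u)\subset B(\gamma(kL),3\delta).
\end{equation}

Given $x$, let $K=\lfloor d(z,x)/L\rfloor$ and $u_{K+1}=x$. For $k=K,\dots,1$ choose $u_k\in Q_k(u_{k+1})$ at random, with probability proportional to $m$. Let $\nu_x$ be the law of $u_1$.

Let $\gamma$ be a geodesic from $z$ to $x$. A vertex $u$ within $4\delta$ of $w=\gamma((k+1)L)$ has $(u|w)_z\geq kL$, so \eqref{balls} applies to it. By induction, $u_k$ is within $3\delta$ of $\gamma(kL)$ for $k\leq K$. In particular, $\nu_x$ is supported within $3\delta$ of $\hat x=\gamma(\min(L,d(z,x)))$.

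Suppose $(x|x')_z\geq(k+1)L$. The points with index $k+1$ of the processes for $x$ and $x'$ are both within $4\delta$ of $w$. By \eqref{balls}, the two laws of the next point have a common part of mass at least $D^{-3\delta}$. Hence the processes can be coupled so that they merge with at least this probability at each such step. The total variation distance between $\nu_x$ and $\nu_{x'}$ is therefore at most $C\kappa^{(x|x')_z}$.

Define $p(z;x,y)$ as the probability that $(u|v)_z\leq7\delta$, for independent $u,v$ with laws $\nu_x,\nu_y$. The second property follows at once. For the first, note that $(u|v)_z$ is within $6\delta$ of $(\hat x|\hat y)_z$. This last product is at most $(x|y)_z$, and it is at least $L-\delta/2$ when $(x|y)_z\geq L$.
\end{proof}

\noindent
Let $Z(x,y)$ be the finite set $\{z\in V:(x|y)_z<L\}$. For $z$ in this set, the number $s=\max(0,d(x,z)-L)$ is at most $(z|y)_x$. So for any geodesic $\gamma$ from $x$ to $y$,
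\begin{equation}
\label{cylinder}
d(z,\gamma(s))\leq L+\delta\leq2L.
\end{equation}
It follows that the points of $Z(x,y)$ at a given distance from $x$ have total weight at most $C$. It also follows that $d(z,z')\leq|d(x,z)-d(x,z')|+4L$ on $Z(x,y)$.

Fix $0<\lambda\leq\frac12D^{-6L}$, and let $U_z$, $z\in V$, be independent and uniform in $[0,1]$. Call $z$ a {\it candidate} if $U_z<\lambda m(z)$. A candidate is {\it isolated} if there is no other candidate within distance $6L$. A {\it mark} of the edge $[x,y]$ is an isolated candidate $z$ with
$$U_z<\lambda m(z)\,p(z;x,y).$$

The marks of $[x,y]$ lie in $Z(x,y)$, so their distances from $x$ differ pairwise by more than $2L$. Let $\Lambda(x,y)=(z_1,\dots,z_l)$ list them by increasing distance from $x$. On $Z(x,y)$ we have $0\leq d(x,z)+d(z,y)-d(x,y)<2L$. Hence $\Lambda(y,x)$ is the same list reversed. We may thus define $\theta$ as the identity in degree $0$, and in degree $1$ by
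$$\theta[x,y]=[x,z_1]+[z_1,z_2]+\dots+[z_l,y].$$

To extend $\theta$, let $c$ be a cycle of positive dimension. Split it into connected components, simplices with a common vertex being placed in the same component. Each component is a cycle. Cone it from each of its own vertices and take the average. Let $\Fill c$ be the sum of these averages over the components. Then
$$\partial\Fill c=c,\qquad\|\Fill c\|\leq\|c\|,\qquad\Fill(-c)=-\Fill c,$$
and $\Fill\partial s=s$ for every simplex $s$ of dimension at least $2$. For such simplices put $\theta s=\Fill\theta\partial s$, and extend linearly. This defines a random chain map $\theta:C_*(V)\to C_*(V)$, whose law is invariant under conjugation by $\Gamma$.

\subsection*{The image of a simplex}
Consider a triangle $T=[x_0,x_1,x_2]$, and let $\{i,j,k\}=\{0,1,2\}$. Put
$$a_i=(x_j|x_k)_{x_i},\qquad h_i(z)=a_i-d(x_i,z),\qquad h=\max(h_0,h_1,h_2).$$
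One should think of $h_i$ as the distance from the center of $T$ along the leg ending at $x_i$. We have $h_i+h_j=-2(x_i|x_j)_z\leq0$. Therefore
\begin{equation}
\label{legs}
(x_j|x_k)_z=-\tfrac12\big(h_j(z)+h_k(z)\big)\geq h_i(z).
\end{equation}
In particular, a vertex with $h_i\geq L$ is not a mark of $[x_j,x_k]$.

Call a mark of a side of $T$ {\it exceptional} if $h<L$ there, or if it is a mark of only one side. Let $N_T$ be the number of exceptional vertices. Every other mark has $h_i\geq L$ for exactly one $i$, and is a mark of both sides at $x_i$. Let $A_i$ list these marks by increasing distance from $x_i$. After the exceptional marks are deleted,
\begin{equation}
\label{tripod}
\Lambda(x_i,x_j)\text{ consists of }A_i\text{ followed by }A_j\text{ reversed.}
\end{equation}

\begin{lem}
\label{triangle}
We have $\EE N_T\leq C\lambda$ and $\|\theta\partial T\|\leq3+9N_T$. There is a random integer $r_T\geq1$ such that $N_T\leq Cr_T$, the vertices of $\theta\partial T$ form a set of diameter at most $13r_T$, and
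$$\PP(r_T>t)\leq Ce^{-\lambda t/C}\qquad(t\geq0).$$
\end{lem}

\begin{proof}
Let $Z$ be the union of the three sets $Z(x_i,x_j)$. For $t\geq L$ put $Y_t=\{z\in Z:h(z)\leq t\}$. If $z\in Y_t\cap Z(x_i,x_j)$, then $h_i+h_j>-2L$, so $|h_i(z)|\leq t+2L$. By \eqref{cylinder}, $z$ is within $t+5L$ of the point at distance $a_i$ from $x_i$ on a fixed geodesic to $x_j$. These three points, one on each side, are within $\delta$ of each other. Hence $\diam Y_t\leq13t$.

In particular $m(Y_L)\leq C$. Also, for each $t\geq L$ the points of $Z$ with $h=t$ have total weight at most $C$.

Any vertex $z$ is exceptional with probability at most $\lambda m(z)$. If $h_i(z)\geq L$, then $z$ can be exceptional only when $U_z$ lies between $\lambda m(z)p(z;x_i,x_j)$ and $\lambda m(z)p(z;x_i,x_k)$. By Lemma~\ref{between} and \eqref{legs}, this has probability at most $C\lambda m(z)\kappa^{h(z)}$. Summing over $z$ gives $\EE N_T\leq C\lambda$. It also shows that, for $t\geq L$, there is an exceptional vertex with $h\geq t$ with probability at most $C\kappa^t$.

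Deleting a mark from a side changes the image of that side by the boundary of a triangle. Once all exceptional marks are deleted, \eqref{tripod} shows that the three sides cancel except for at most three edges. Thus $\|\theta\partial T\|\leq3+9N_T$.

Let $r_T$ be the least integer $t\geq2L$ such that:
\begin{itemize}
\item[(i)] every exceptional vertex has $h<t/2$;
\item[(ii)] for each $i$ with $a_i>t$, the list $A_i$ contains a vertex $e_i$ with $t/2\leq h(e_i)\leq t$.
\end{itemize}
Both conditions hold when $t>2\max a_i$. Take $t=r_T$, and put $e_i=x_i$ if $a_i\leq t$. By (i), the two marked paths leaving $x_i$ coincide up to $e_i$, so these parts cancel in $\theta\partial T$. The remaining part of each side, from $e_i$ to $e_j$, lies in $Y_t$. This gives the bound on the diameter.

The exceptional marks of $[x_i,x_j]$ have distinct values of $h_i$, and these lie in $[-t-2L,t]$. So $N_T\leq Cr_T$.

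Finally, fix an integer $t\geq2L$. Condition (i) fails with probability at most $C\kappa^{t/2}$. If $a_i>t$, a geodesic from $x_i$ to $x_j$ contains at least $t/C-1$ vertices $v$ with $t/2+1\leq h_i(v)\leq t-1$ and mutual distances at least $13L$. The ball $B(v,1)$ contains at most one isolated candidate, so it contains one with probability at least
$$\sum_{z\in B(v,1)}\lambda m(z)(1-\lambda D^{6L})\geq\lambda/2.$$
These events are independent for different $v$. Such a candidate has $p(z;x_i,x_j)=1$, so it is a mark. If (i) holds, it belongs to $A_i$ and can serve as $e_i$. Hence
$$\PP(r_T>t)\leq C\kappa^{t/2}+3(1-\lambda/2)^{t/C-1},$$
which gives the required tail.
\end{proof}

\noindent
The next lemma is the reason that no constant is lost in higher dimensions.

\begin{lem}
\label{tame}
Let $\sigma=[x_0,\dots,x_q]$ with $q\geq2$. If $N_T=0$ for all triangles $T$ of $\sigma$, then $\theta\sigma$ is zero or a single simplex.
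\end{lem}

\begin{proof}
Say that a mark {\it separates} $i$ from $j$ if it belongs to $\Lambda(x_i,x_j)$. By \eqref{tripod}, a mark lies on none or on two of the sides of each triangle. So each mark of an edge of $\sigma$ divides the indices into two classes, and separates exactly the pairs from different classes. Moreover, the marks separating $i$ from both $j$ and $k$ form a common initial segment of $\Lambda(x_i,x_j)$ and $\Lambda(x_i,x_k)$.

Two marks cannot cross. That is, $z$ and $z'$ cannot divide four indices as $ij|kl$ and $ik|jl$ respectively. For then the triangle $i,l,j$ would put $z'$ before $z$ in $\Lambda(x_i,x_l)$, while the triangle $i,l,k$ would put $z$ before $z'$.

Call $\sigma$ {\it split} if some mark has at least two indices in each class. We prove by induction on $q$ that $\theta\sigma=0$ if $\sigma$ is split, and that otherwise
$$\theta\sigma=[x_0',\dots,x_q'].$$
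Here $x_i'$ is the last mark, counted from $x_i$, which separates $i$ from all the other indices, and $x_i'=x_i$ if there is none. For $q=2$ this follows from \eqref{tripod}. Let $q\geq3$.

If $\sigma$ is not split, then neither are its faces, and they have the same points $x_i'$. Thus $\theta\partial\sigma=\partial[x_0',\dots,x_q']$, and we apply $\Fill$.

Suppose that $\sigma$ is split by $z$. The faces which are still split by $z$ have image zero. Any other face is obtained by deleting an index from a class with exactly two elements. Let $\{i,i'\}$ be such a class and $J$ the other class. The two corresponding faces $[x_i,x_J]$ and $[x_{i'},x_J]$ enter $\partial\sigma$ with opposite signs. It suffices to show that they have the same image.

A mark which separates two indices of $J$ does not separate $i$ from $i'$, since it would then cross $z$. So one of the two faces is split if and only if the other is. If neither is, the points $x_j'$ with $j\in J$ are the same for both faces. Fix $j\in J$. For the first face, $x_i'$ is the first mark in $\Lambda(x_j,x_i)$ that does not separate two indices of $J$, and it comes no later than $z$. The same description holds for the second face, with $i'$ in place of $i$. Since $\Lambda(x_j,x_i)$ and $\Lambda(x_j,x_{i'})$ agree up to and including $z$, the two points coincide. Hence $\theta\partial\sigma=0$, and so $\theta\sigma=0$.
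\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $\Theta\sigma=\EE\,\psi\theta\sigma$. For each simplex $\sigma$ the chain $\theta\sigma$ takes finitely many values, so $\Theta$ is a chain map into $C_*(P_R)$. It is equivariant because the law of $\theta$ is invariant.

Let $\sigma$ be an $n$-simplex. Put $N=\sum N_T$ and $r=\sum r_T$, the sums being over the triangles of $\sigma$. As $\Fill$ does not increase norms, Lemma~\ref{triangle} gives $\|\theta\sigma\|\leq C(1+N)$. By Lemma~\ref{tame}, the norm is at most $1$ when $N=0$. So
$$\|\theta\sigma\|\leq1+CN\leq Cr.$$

Take the vertex sets of the cycles $\theta\partial T$, and merge overlapping ones until disjoint clusters remain. Each cluster has diameter at most $13r$. The operation $\Fill$ acts on connected components separately. By induction on dimension, every simplex in the image of a face of $\sigma$ of dimension at least $2$ therefore lies in one cluster.

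If $13r\leq R$, it follows that $\psi\theta\sigma=\theta\sigma$. In any case $\|\psi\theta\sigma\|\leq Cr^{n+1}$ by Lemma~\ref{rips}. Taking expectations and using Lemma~\ref{triangle}, we get a constant $C_1\geq1$, independent of $\lambda$ and $R$, with
$$\|\Theta\sigma\|\leq1+C_1\lambda+C_1(R+\lambda^{-1})^{n+1}e^{-\lambda R/C_1}.$$
Take $\lambda=(n+2)C_1(\log R)/R$. Choose $R_0\geq\max(3,2\delta)$ so that $\lambda\leq\frac12D^{-6L}$ for $R\geq R_0$. Then the last term is at most $C/R$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Given a presentation of a hyperbolic group, the algorithm of Papasoglu \cite{Pa} halts and produces a linear isoperimetric inequality and a hyperbolicity constant. We obtain a solution of the word problem, and numbers $\delta,D$ for which the Cayley graph is a $(\delta,D)$-graph. From these we compute $R_0$ and $C_0$.

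Write the given cycle as $z\in C_n(\Gamma)_\Gamma$. Start with an integer $R\geq R_0$ so large that $z$ lies in $P_R$, and proceed as follows:
\begin{itemize}
\item list the finitely many orbits of simplices of $P_R$ of dimensions $n$ and $n+1$, each of which has a representative in the ball of radius $R$ about the identity;
\item by linear programming, find the rational number
$$b_R=\min\{\|z+\partial c\|:c\in C_{n+1}(P_R)_\Gamma\}=\|\alpha\|_R,$$
and put $l_R=b_R/(1+\ve_R)$;
\item if $b_R-l_R<2^{-k}$, output $b_R$; otherwise increase $R$ by one and repeat.
\end{itemize}

\medskip\noindent
{\bf Termination.} We have $b_R\leq\|z\|$. Hence $b_R-l_R\leq\ve_R\|z\|$, which tends to $0$.

\medskip\noindent
{\bf Correctness.} By \eqref{sandwich}, $l_R\leq\|\alpha\|\leq b_R$ at every step.

\medskip
For a triangulated manifold $M$, a maximal tree in the $1$-skeleton gives a presentation of $\pi_1M$ and labels each edge by a group element. These labels turn the fundamental cycle into a bar cycle. Its class has seminorm $\|M\|$ by Proposition~\ref{facts}.
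\end{proof}

\subsection*{The local formula}
Let $M$ be as in Theorem~\ref{secondthm}, let $X$ be its universal cover with distance $d_X$, and let $\Gamma=\pi_1M$. From now on constants depend only on $n$, $a$ and the arguments shown. Volumes of balls in $X$ lie between those in curvature $0$ and those in curvature $-a^2$.

Divide $M$ into finitely many Borel sets of positive volume which lift to cells of diameter at most $1$ in $X$. Choose, equivariantly, a point in each cell. Let $V$ be the set of these points, and let $\pi:X\to V$ send each cell to its point. Join two points of $V$ when $d_X\leq3$. Let $m(v)$ be the volume of the cell of $v$ divided by that of the Euclidean unit ball.

The graph metric satisfies $d_X/3\leq d\leq d_X+1$. Since hyperbolicity is quantitatively invariant under quasi-isometry \cite{BH}, we obtain a $(\delta,D)$-graph with $\delta,D$ depending only on $n$ and $a$. The weights make this true however small the injectivity radius of $M$ is.

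The graph is not canonical, so we pass to chains with densities, in the spirit of Gromov's smoothing \cite{Gr}. A {\it diffuse $k$-chain} is a bounded alternating Borel function $u$ on $X^{k+1}$, supported on tuples of bounded diameter. It stands for $\int u(x)[x_0,\dots,x_k]\,dx$, so its boundary is
$$\partial u(x_1,\dots,x_k)=(k+1)\int_Xu(y,x_1,\dots,x_k)\,dy.$$
We use chains which are either compactly supported or $\Gamma$-invariant. The norm is the integral of $|u|$ over $X^{k+1}$ in the first case and over $X^{k+1}/\Gamma$ in the second. The sum $\Sigma u$ of all translates takes chains of the first kind to chains of the second. It commutes with $\partial$ and does not increase norms.

Fix a smooth function $f\geq0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\varphi_x(y)=\frac{f(d_X(x,y))}{\int_Xf(d_X(x',y))\,dx'}.$$
Then $\int\varphi_x(y)\,dx=1$ and $|\varphi_x|+|d\varphi_x|\leq C$. Define
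$$\zeta(x_0,\dots,x_n)=\int_X\varphi_{x_0}\,d\varphi_{x_1}\wedge\dots\wedge d\varphi_{x_n}.$$
This function is invariant, and it is alternating by Stokes' theorem. It is bounded by $C$ and vanishes on tuples of diameter greater than $2$.

\begin{lem}
\label{diffuse}
Every invariant diffuse $(n+1)$-chain $\beta$ satisfies $\|\zeta+\partial\beta\|\geq\|M\|$. For each $\ve>0$ there are $K$ and $\rho\geq2$, depending only on $n,a,\ve$, and such a chain $\beta$, supported on tuples of diameter at most $\rho$, with
$$|\beta|\leq K,\qquad\|\zeta+\partial\beta\|\leq\|M\|+\ve\vol M.$$
\end{lem}

\begin{proof}
For $s=[v_0,\dots,v_k]$ let $\Delta_s$ be the smooth singular simplex which sends $(t_0,\dots,t_k)$ to the minimum point of $\sum t_i\,d_X(v_i,\cdot)^2$; see \cite{Ka}. This construction is compatible with isometries, faces and permutations. The simplex $\Delta_s$ lies in the convex hull of its vertices. Its Lipschitz constant is at most $C\diam s$, because the Hessian of $\frac12d_X(v,\cdot)^2$ is at least the identity.

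Let $\Alt$ denote the signed average over permutations of $x_0,\dots,x_k$. Define compactly supported diffuse chains by
$$Ss=\Alt\big(\varphi_{x_0}(v_0)\cdots\varphi_{x_k}(v_k)\big),\qquad
Ws=\int_{\Delta_s}\Alt\big(\varphi_{x_0}\,d\varphi_{x_1}\wedge\dots\wedge d\varphi_{x_k}\big).$$
The integrands in the second formula are Whitney's forms \cite{Wh}. The map $S$ is a chain map of norm at most $1$. The map $W$ is also a chain map: since $\int\varphi_x\,dx=1$ and $\int d\varphi_x\,dx=0$, both $\partial Ws$ and $W\partial s$ equal $\int_{\Delta_s}d\varphi_{x_1}\wedge\dots\wedge d\varphi_{x_k}$. Both maps are equivariant, and they agree in degree $0$.

Let $z\in C_n(V)_\Gamma$ be any cycle representing $[M]$. Integrating an $n$-form on $M$ over the simplices $\Delta_s$ of $z$ gives its integral over $M$. Hence $\Sigma Wz=\zeta$.

Pushing forward by $\pi$ takes diffuse chains to finite chains on $V$. It commutes with $\partial$ and does not increase norms. The composition $\pi_*W$ preserves the augmentation, so it induces the identity on $H_*(\Gamma;\RR)$. Thus $\pi_*(\zeta+\partial\beta)$ represents $[M]$, which proves the first assertion. In particular,
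$$\|M\|\leq\|\zeta\|\leq C\vol M.$$

By \eqref{sandwich} we can now choose $R=R(n,a,\ve)$ and a representative $z$ in $P_R$ with $\|z\|\leq\|M\|+\frac\ve3\vol M$.

For $v\in V$ let $J_vu=\Alt\big(\varphi_{x_0}(v)\,u(x_1,\dots,x_{k+1})\big)$. This is a cone operator: $\partial J_vu=u$ for cycles $u$ of positive dimension. Put $H=0$ in degree $0$. Inductively, let $Hs$ be the average over the vertices $v$ of $s$ of
$$J_v(Ss-Ws-H\partial s).$$
Then $H$ is equivariant and $\partial H+H\partial=S-W$. For an $n$-simplex $s$ of $P_R$, the function $Hs$ is bounded by $C(R)$. It is supported on tuples within $R_1=3R+1$ of each vertex of $s$. Therefore $\beta^0=\Sigma Hz$ is supported on tuples of diameter at most $\rho=2R_1$, and
$$\zeta+\partial\beta^0=\Sigma Sz,\qquad\|\beta^0\|\leq C(R,\ve)\vol M.$$

It remains to truncate $\beta^0$. Write $z=\sum z_s s$ with $\sum|z_s|=\|z\|$. Let $\nu$ be the invariant measure on $X$ which places mass $|z_s|$ on each translate of one chosen vertex of $s$. Then
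$$|\beta^0(x_0,\dots,x_{n+1})|\leq C(R)\,\nu(B_X(x_0,R_1)),\qquad
\int_M\nu(B_X(\tilde x,t))\,dx\leq C(t,\ve)\vol M.$$
For parameters $t$ and $N$ put
$$E=\{x:\nu(B_X(x,R_1))>N\},\qquad\chi(x)=\min(1,d_X(x,E)/t),$$
with $\chi\equiv1$ if $E$ is empty. Extend $\chi$ to tuples by taking the minimum over their entries. Let $\beta=\chi\beta^0$, so that $|\beta|\leq C(R)N$. We have
$$\zeta+\partial\beta=\chi\,\Sigma Sz+(1-\chi)\zeta+\big(\partial(\chi\beta^0)-\chi\,\partial\beta^0\big).$$
The first term has norm at most $\|z\|$. The third has norm at most $(n+2)\rho\|\beta^0\|/t$, because $\chi$ is $1/t$-Lipschitz on $X$. Finally, $\chi(x)<1$ implies $\nu(B_X(x,R_1+t))>N$. By Markov's inequality the second term has norm at most $C(R,t,\ve)\vol M/N$. Choose first $t$ and then $N$ so that the second and third terms each have norm at most $\frac\ve3\vol M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{secondthm}]
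We minimize $\|\zeta+\partial\beta\|$ by a fixed number of steps of projected gradient descent. That suitable linear programs can be solved approximately by local iteration is a familiar idea in distributed computing; see \cite{KMW}.

Let $K$, $\rho$ and $\beta$ be given by Lemma~\ref{diffuse}, applied with $\ve/2$. On tuples $x\in X^{n+2}$ put
$$w(x)=\max\big(0,\min(1,\rho+1-\diam x)\big),$$
and let $\partial^*$ be the simplicial coboundary on functions. Fix $\eta,\tau>0$. Starting from $\beta_0=0$, define
$$u_j=\zeta+\partial\beta_j,\qquad G_j=\partial^*\Big(u_j\big/\sqrt{u_j^2+\eta^2}\Big),$$
and let $\beta_{j+1}(x)$ be the point of $[-Kw(x),Kw(x)]$ nearest to $\beta_j(x)-\tau G_j(x)$. All these functions are alternating, and $|G_j|\leq n+2$. They are defined in terms of the oriented manifold $X$ alone. Reversing the orientation changes their signs. For an integer $J$ put
$$F(X,x)=\frac1J\sum_{j<J}\int_{X^n}|u_j(x,x_1,\dots,x_n)|\,dx_1\cdots dx_n.$$
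This depends only on a ball about $x$ of radius at most $C(\rho,J)$. Its integral over $M$ is the average of the norms $\|u_j\|$. By Lemma~\ref{diffuse}, this average is at least $\|M\|$.

For the upper bound, let $\Omega\subset X^{n+2}/\Gamma$ be the set of tuples of diameter at most $\rho+1$. Its measure is $|\Omega|\leq C(\rho)\vol M$. Consider the convex functional
$$\Phi(\beta')=\int_{X^{n+1}/\Gamma}\Big(\sqrt{(\zeta+\partial\beta')^2+\eta^2}-\eta\Big)$$
on bounded alternating functions on $\Omega$. It satisfies
$$0\leq\|\zeta+\partial\beta'\|-\Phi(\beta')\leq C(\rho)\,\eta\vol M.$$
On alternating functions $\partial^*$ is adjoint to $\partial$, so convexity gives $\langle G_j,\beta_j-\beta\rangle\geq\Phi(\beta_j)-\Phi(\beta)$ in $L^2(\Omega)$. Since $|\beta|\leq Kw$, passing to the nearest point does not increase the distance to $\beta$. Hence
$$\|\beta_{j+1}-\beta\|_2^2\leq\|\beta_j-\beta\|_2^2-2\tau\big(\Phi(\beta_j)-\Phi(\beta)\big)+\tau^2(n+2)^2|\Omega|.$$
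Summing over $j<J$ we find
$$\frac1J\sum_{j<J}\|u_j\|\leq\|\zeta+\partial\beta\|+C(\rho)\Big(\eta+\tau+\frac{K^2}{\tau J}\Big)\vol M.$$
Choose $\eta$ and $\tau$ small, and then $J$ large, so that the last term is at most $\frac\ve2\vol M$. These choices do not depend on $M$, and they give the upper bound.

It remains to check continuity. By the Cheeger--Gromov compactness theorem \cite{Pe}, every sequence in $\cX$ has a subsequence converging in the pointed $C^{1,\alpha}$ topology, for $0<\alpha<1$, to a complete manifold with a $C^{1,\alpha}$ metric. Our formulas use only distance, volume and integrals of Lipschitz forms. So they make sense on such a limit and depend only on its isometry class. This defines $F$ on $\overline\cX$.

Along such a subsequence, identify large balls by the comparison diffeomorphisms and choose orientations compatibly. Distances and volume densities converge locally uniformly. The functions $\varphi_x$ converge uniformly, with bounded Lipschitz constants. By the weak continuity of Jacobians, $\zeta$ converges pointwise and boundedly. By induction and dominated convergence, so do all the $\beta_j$ and $u_j$, and the values of $F$ converge. As $\cX$ is dense in $\overline\cX$, the function $F$ is continuous.
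\end{proof}

\section{Conclusion}

For hyperbolic groups, the Gromov seminorm is approximated by finite linear programs, at a rate which depends only on the hyperbolicity constant, the number of generators and the degree. Since the error in \eqref{sandwich} is relative, it controls all classes at once. We thus also have a statement about sets, in the sense of computability used in \cite{BBY}:

\begin{prop}
Let $\Gamma$ be hyperbolic, let $n\geq2$, and fix a rational basis of $H_n(\Gamma;\RR)$. The unit ball $B$ of the Gromov seminorm is compact, and an algorithm produces rational polytopes within any prescribed Hausdorff distance of it.
\end{prop}

\begin{proof}
The unit ball $B_R$ of $\|\cdot\|_R$ is the image in homology of the cycles of norm at most $1$ in the finite-dimensional space $C_n(P_R)_\Gamma$. So it is a rational polytope, and it can be computed. By \eqref{sandwich},
$$B_R\subset B\subset(1+\ve_R)B_R.$$
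Thus $B$ is bounded, and its Hausdorff distance from $B_R$ is at most $\ve_R\max_{B_R}|\cdot|$. This bound is computable and tends to $0$.
\end{proof}

\noindent
The compactness of $B$ was known from Mineyev's work \cite{Mi}. It also shows the limits of our method. The estimate \eqref{sandwich} must fail for any group with a finite classifying space in which a non-zero class has zero seminorm, such as ${\mathbb Z}^2$. We do not know whether Theorems~\ref{mainthm} and~\ref{secondthm} extend to non-positive curvature, or whether the proportionality constants of all symmetric spaces of higher rank are computable.

The algorithm is also slow. For a fixed class, precision $\ve$ is reached at a scale $R=O(\ve^{-1}\log\ve^{-1})$, where the linear program has $e^{O(R)}$ variables. It would be interesting to know whether time polynomial in $1/\ve$ is enough.

\begin{thebibliography}{ABBG}

\bibitem[ABBG]{ABBG} M. Abert, N. Bergeron, I. Biringer, T. Gelander, {\it Convergence of normalized Betti numbers in nonpositive curvature}, Duke Math. J. 172 (2023).

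\bibitem[BBY]{BBY} I. Binder, M. Braverman, M. Yampolsky, {\it Filled Julia sets with empty interior are computable}, Found. Comput. Math. 7 (2007).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bu]{Bu} M. Bucher-Karlsson, {\it The simplicial volume of closed manifolds covered by ${\mathbb H}^2\times{\mathbb H}^2$}, J. Topol. 1 (2008).

\bibitem[El]{El} G. Elek, {\it Betti numbers are testable}, in: Fete of Combinatorics and Computer Science, Springer, 2010.

\bibitem[Fr]{Fr} R. Frigerio, {\it Bounded cohomology of discrete groups}, Amer. Math. Soc., 2017.

\bibitem[Gr]{Gr} M. Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[HL1]{HL1} N. Heuer, C. L\"oh, {\it Transcendental simplicial volumes}, arXiv:1911.06386.

\bibitem[HL2]{HL2} N. Heuer, C. L\"oh, {\it Simplicial volume of one-relator groups and stable commutator length}, arXiv:1911.02470.

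\bibitem[Ka]{Ka} H. Karcher, {\it Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977).

\bibitem[KMW]{KMW} F. Kuhn, T. Moscibroda, R. Wattenhofer, {\it The price of being near-sighted}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2006.

\bibitem[Mi]{Mi} I. Mineyev, {\it Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem[Pa]{Pa} P. Papasoglu, {\it An algorithm detecting hyperbolic groups}, in: Geometric and computational perspectives on infinite groups, DIMACS Ser. 25, Amer. Math. Soc., 1996.

\bibitem[Pe]{Pe} P. Petersen, {\it Riemannian geometry}, 3rd ed., Springer, 2016.

\bibitem[Pi]{Pi} H. Pieters, {\it New bounds for the simplicial volume of complex hyperbolic surfaces}, preprint, 2018.

\bibitem[RS]{RS} E. Rips, Z. Sela, {\it Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995).

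\bibitem[Th]{Th} W. Thurston, {\it The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[We]{We} S. Weinberger, {\it Computers, rigidity, and moduli}, Princeton Univ. Press, 2005.

\bibitem[Wh]{Wh} H. Whitney, {\it Geometric integration theory}, Princeton Univ. Press, 1957.

\end{thebibliography}

\end{document}
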